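# Weak Factors and the Minimax Rate of Quantile Regression with Interactive Fixed Effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how accurately the slope of a quantile panel regression with interactive fixed effects can be estimated when the factors may be weak. Let $N$ and $T$ be of the same order, let $n=\sqrt{NT}$, and let the conditional densities be Hölder continuous of order $s$. We show that the minimax rate is
$$n^{-1/2-\min\{s/2,\;s/(2s+1)\}},$$
with no logarithmic factor. For Lipschitz densities it is $(NT)^{-5/12}$. In contrast to mean regression, the parametric rate is therefore unattainable for every $s$. We also locate the factor strength at which the loss disappears. If the factors are delocalized and exceed the noise level by a power of $\log n$, our estimator is $\sqrt{NT}$-consistent for $s\ge1$. For $s>1$ it is asymptotically normal, with no bias and a known variance. The estimator uses only convex programs and matrix operations. It corrects a nuclear norm penalized fit with a sequentially chosen instrument that offsets the unknown densities without estimating them consistently.

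## 1 Introduction

Interactive fixed effects allow a panel regression to control for common shocks to which units respond differently. Researchers rarely know how many shocks there are or how strong they are. In mean regression this ignorance does not affect the attainable rate. When $N\asymp T$, the slope can be estimated at rate $(NT)^{-1/2}$ whatever the strength of the factors (Zhu, 2019; Armstrong, Weidner and Zeleneev, 2022).

The corresponding question for quantile regression has been open. Feng (2024) proposes a nuclear norm penalized estimator that needs neither the number of factors nor a strength condition, but its error bound for the slope is only $(NT)^{-1/4}$, up to logarithms. He conjectures that a few unpenalized iterations would restore the parametric rate and permit inference.

In this paper, we determine what any such second step can achieve. Without a strength condition, the best rate lies strictly between $(NT)^{-1/4}$ and $(NT)^{-1/2}$, and we find it exactly. With delocalized factors slightly above the detection threshold, a second step does deliver the parametric rate and normal inference. One estimator attains both results.

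To see why quantiles are harder than means, consider a binary regressor and the model
$$Y_{it}=c_{X_{it}}(U_{it}-u)+\lambda_i\phi_t\,a(U_{it}),\qquad U_{it}\sim\mathrm{Unif}[0,1].\tag{1.1}$$
Here $c_0\ne c_1$, the $\lambda_i$ and $\phi_t$ are random signs, and $a(v)=\epsilon+\tau(v-u)$ for $v$ near $u$. The slope at quantile $u$ is zero. The factor shifts that quantile by $\pm\epsilon$, and it also changes the density there by a multiple of $\pm\tau$. If the factor is averaged out, the two effects interact and the $u$-th quantile becomes $-\epsilon\tau/c_{X_{it}}$, which depends on the regressor. The factor cannot be detected when $\epsilon$ and $\tau$ are small multiples of $n^{-1/2}$ and $n^{-s/(2s+1)}$. For $s\ge1/2$, the product of these two quantities is the minimax rate.

Attaining this rate poses a different problem. The debiasing method of Armstrong et al. (2022) uses weights $A_{it}$ that form a matrix with a small spectral norm. Its quantile analogue needs the weights $A_{it}/f_{it}$, where $f_{it}$ is the density in cell $(i,t)$. Each density is observed through a single draw and cannot be estimated. We use only the fact that it is positive. We visit the cells in order and give each a weight of fixed size, with the sign that reduces the imbalance accumulated so far.

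This paper adds to the literature on panel quantile regression. Belloni, Chen, Madrid Padilla and Wang (2023) derive rates for a related penalized estimator. Distribution theory is available when the factors are strong (Ando and Bai, 2020; Chen, Dolado and Gonzalo, 2021; Wang, Su and Zhang, 2022) or can be recovered from the regressors (Chen, 2021). Chen and Feng (2025) treat a model without regressors in which each factor is strong at some quantile. Chiang and Wu (2026) and Arellano, Higgins and Weidner (2026) obtain bias-corrected inference for additive effects. To our knowledge, no earlier paper improves on $(NT)^{-1/4}$ uniformly over factor strength or gives a lower bound slower than $(NT)^{-1/2}$ for this problem.

Our methods draw on several other literatures. The lower bound combines the second moment method for spiked matrices (see Perry, Wein, Bandeira and Moitra, 2018) with the paired perturbations of Robins, Tchetgen Tchetgen, Li and van der Vaart (2009). The sign rule is in the spirit of Blackwell (1956) and of defensive forecasting (Vovk, Takemura and Shafer, 2005). Deshpande, Mackey, Syrgkanis and Taddy (2018) use sequential weights to debias least squares. Our matrix potential is that of Batson, Spielman and Srivastava (2012), in the form given by Allen-Zhu, Liao and Orecchia (2015). The refinement uses the orthographic retraction (Absil and Oseledets, 2015) and fresh data at each step (Jain, Netrapalli and Sanghavi, 2013). The last step is a split-sample jackknife, as in Dhaene and Jochmans (2015).

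Section 2 defines the model and the estimator. Section 3 explains the argument and states four lemmas. Section 4 gives the main results, and Section 5 concludes. All proofs are in the Appendix.

### Notation

The spectral, Frobenius, nuclear and maximum norms are $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_*$ and $\|\cdot\|_\infty$, and $|\cdot|$ is the Euclidean norm. We write $\langle\cdot,\cdot\rangle$ for the trace inner product and $\circ$ for the entrywise product. Set $n=\sqrt{NT}$, $\ell=\log n$ and $s'=s\wedge1$. The norm $\|f\|_{C^s}$ is the sum of the sup norms of $f,\dots,f^{(k)}$ and the $(s-k)$-Hölder seminorm of $f^{(k)}$, where $k=\lceil s\rceil-1$.

Unsubscripted constants $c,C>0$ depend only on the fixed quantities in Section 2. Inequalities are asserted for large $n$. "W.p.a.1" means with probability approaching one, uniformly over the class under discussion.

## 2 The Model and the Estimator

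We condition on the regressors and the fixed effects. Let $X_1,\dots,X_p$ be the $N\times T$ regressor matrices and $X\cdot b=\sum_jb_jX_j$. For a parameter $\vartheta=(b,L)$, put
$$Q(\vartheta)=X\cdot b+L,\qquad \|\vartheta\|_\diamond=n|b|+\|L\|_* .$$
The true value is $\vartheta_0=(\beta_0,L_0)$, and $Q_0=Q(\vartheta_0)$ has entries $q_{it}$. Fix $u\in(0,1)$, integers $p,r\ge1$, reals $s,\alpha>0$, and $M\ge4(\alpha+1)/(u\wedge(1-u))$. Throughout, $1/M\le N/T\le M$.

**Assumption 1.** (i) The $Y_{it}$ are independent and $\mathbb P(Y_{it}\le q_{it})=u$. Moreover, $\operatorname{rank}L_0\le r$ and $\|Q_0\|_\infty\le\alpha$. (ii) On $I=[-\alpha-1,\alpha+1]$, each $Y_{it}$ has a density $f_{it}\ge1/M$ with $\|f_{it}\|_{C^s(I)}\le M$.

The densities may vary arbitrarily across cells, and no moments are required. We write $\mathcal P$ for the class of laws that satisfy Assumption 1.

**Assumption 2.** For each $j$, $\|X_j\|_\infty\le M$, and there is a matrix $A_j$ with $\|A_j\|_\infty\le M$, $\|A_j\|\le M\sqrt n$, and $\langle A_j,X_l\rangle=n^2\mathbb 1(j=l)$ for all $l$.

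Assumption 2 is maintained throughout. It involves only observables, and finding $A_j$ is a convex feasibility problem.

**Example 1.** Let $X_j=H_j+E_j$, where $H_j$ is any bounded matrix, possibly built from the fixed effects. Suppose the vectors $(E_{j,it})_j$ are bounded, centered and independent across cells, with average covariance bounded away from singularity. For large $M$, Assumption 2 then holds w.p.a.1, with each $A_j$ a linear combination of $E_1,\dots,E_p$.

We estimate $\beta_{0,1}$ and write $A=A_1$. The other coordinates are treated in the same way. Let $[y]$ be the point of $I$ closest to $y$, and define the score
$$\psi_{it}(y)=u-\mathbb 1(Y_{it}\le[y])-(y-[y]).$$
On $I$ this is the usual quantile score. We apply it to matrices entrywise.

Let $J=\lceil8M^2\ell\rceil$ and $\pi_j=1/\{8(J-j+1)^2\}$. Assign the cells independently to folds. A cell goes to $\mathcal I_0$ or to $\mathcal I_*$ with probability $1/4$ each, and to $\mathcal I_{k,j}$ with probability $\pi_j$, for $k=1,2$ and $j=1,\dots,J$. The remaining cells are unused. The estimator has four stages, in which $C_0$ and $C_1$ are large constants fixed in the proofs.

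**Stage 1 (pilot).** With $\rho_u$ the check function, let $\tilde\vartheta=(\tilde\beta,\tilde L)$ minimize
$$\sum_{(i,t)\in\mathcal I_0}\rho_u\big(Y_{it}-Q(\vartheta)_{it}\big)+3C_0\sqrt n\,\|L\|_*\quad\text{subject to }\|Q(\vartheta)\|_\infty\le\alpha .$$
This is essentially Feng's estimator on a subsample. Let $\hat U,\hat V$ hold the singular vectors of $\tilde L$ whose singular values exceed $\sqrt n\,\ell$, keeping at most the first $r$. Define the linear spaces
$$\mathcal T=\{\hat U\Gamma_1+\Gamma_2\hat V'\},\qquad\mathcal S=\{X\cdot b+G:\ b\in\mathbb R^p,\ G\in\mathcal T\},$$
with orthogonal projections $P_{\mathcal T}$ and $P$. By (A.2) below, the decomposition $X\cdot b+G$ is unique.

**Stage 2 (refinement).** For $G\in\mathcal T$, put $\Pi(G)=G\hat V(\hat U'G\hat V)^{+}\hat U'G$, where $+$ denotes the pseudoinverse. Perform the following run for each $k=1,2$. Let $W_j=\pi_j^{-1}\mathbb 1_{\mathcal I_{k,j}}$ and $\kappa=1/(2M)$. Start from $b_0=\tilde\beta$ and $G_0=P_{\mathcal T}\tilde L$, and for $j=1,\dots,J$ set
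$$X\cdot b_j+G_j=X\cdot b_{j-1}+G_{j-1}+\kappa P\big\{W_j\circ\psi\big(X\cdot b_{j-1}+\Pi(G_{j-1})\big)\big\}.\tag{2.1}$$
Let $\vartheta^{(k)}=(b_J,\Pi(G_J))$. As a safeguard, replace it by $\tilde\vartheta$ if $\|\vartheta^{(k)}-\tilde\vartheta\|_\diamond>C_1\sqrt n$.

**Stage 3 (instrument).** Fix a bounded kernel $K$, supported on $[-1,1]$, with integral one and vanishing moments of orders $1,\dots,\lceil s\rceil-1$. Put
$$h=n^{-1/(2s+1)},\quad \hat f_{it}=\frac1hK\Big(\frac{Y_{it}-Q(\tilde\vartheta)_{it}}h\Big),\quad A^*=4A\circ\mathbb 1_{\mathcal I_*},\quad\bar z=8M^2 .$$
Start from the $T\times T$ matrix $S_0=0$, and for $i=1,\dots,N$ do the following.

1. Let $R_i=(v_iI_T-S_{i-1})^{-1}$, where $v_i>\|S_{i-1}\|$ solves $\operatorname{tr}R_i^2=h^2/T$. With $x_{j,i}$ the $i$-th row of $X_j$, viewed as a column vector, set
$$B_i=\frac T{h^2}R_i^2+\frac1hR_i+\frac1T\sum_{j=1}^px_{j,i}x_{j,i}'+\hat V\hat V'.$$
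2. For $t=1,\dots,T$, with the convention $\operatorname{sgn}0=1$, set
$$Z_{it}=-\bar z\,\mathbb 1_{\mathcal I_*}(i,t)\operatorname{sgn}\Big(\sum_{t'<t}(B_i)_{tt'}D_{it'}\Big),\qquad D_{it}=\hat f_{it}Z_{it}-A^*_{it}.\tag{2.2}$$
3. With $D_i=(D_{i1},\dots,D_{iT})'$, set $m_i=1+D_i'R_iD_i$ and $S_i=S_{i-1}+D_iD_i'/m_i$.

**Stage 4 (correction).** Define $\Theta(\vartheta)=b_1+n^{-2}\langle Z,\psi(Q(\vartheta))\rangle$, where $b_1$ is the first coordinate of $b$. The estimator is
$$\hat\beta_1=2\,\Theta\Big(\frac{\vartheta^{(1)}+\vartheta^{(2)}}2\Big)-\frac{\Theta(\vartheta^{(1)})+\Theta(\vartheta^{(2)})}2 .\tag{2.3}$$

**Remark 1.** The estimator uses an upper bound on the number of factors and no information on their strength. Stage 2 and the jackknife in (2.3) are needed only for Theorem 2. The simpler estimator $\Theta(\tilde\vartheta)$ already attains the rate in Theorem 1.

## 3 Preview of the Main Results and Proof Strategy

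Define
$$\eta_n=n^{-s/(2s+1)}\vee n^{-s/2},\qquad\gamma_n=n^{-1/2}\eta_n .$$
We show that $\gamma_n$ is the minimax rate over $\mathcal P$. To describe factor strength, let $L_0=U\Sigma V'$ be a compact singular value decomposition. Let $\mathcal P(\sigma)$ consist of the laws in $\mathcal P$ for which every nonzero singular value of $L_0$ is at least $\sigma$ and every row of $U$ and $V$ has length at most $M/\sqrt n$. We allow $L_0=0$. Strong factors correspond to $\sigma\asymp n$, and a pure noise matrix has spectral norm of order $\sqrt n$. We show that the parametric rate returns at
$$\sigma_n=\sqrt n\,\ell^{10}.$$

The upper bounds rest on one identity. Let $f_0$ be the matrix with entries $f_{it}(q_{it})$, and let $g_{it}(x)=-\mathbb E\psi_{it}(q_{it}+x)$. By Assumption 1,
$$g_{it}(0)=0,\qquad\frac1M\le\frac{g_{it}(x)-g_{it}(y)}{x-y}\le M,\qquad|g_{it}(x)-f_{0,it}x|\le C|x|^{1+s'}\tag{3.1}$$
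for all real $x\neq y$. Put $\xi(e)=\psi(Q_0+e)+g(e)$. For fixed $e$, its entries are independent centered indicator variables. With $e=Q(\vartheta)-Q_0$, we have
$$n^2\{\Theta(\vartheta)-\beta_{0,1}\}=\Phi(\vartheta-\vartheta_0)+\langle Z,\xi(e)\rangle-\langle Z,g(e)-f_0\circ e\rangle,\tag{3.2}$$
where $\Phi$ is the linear functional
$$\Phi(b,L)=n^2b_1-\langle f_0\circ Z,\;X\cdot b+L\rangle .$$
Since $Z_{it}$ is chosen before $Y_{it}$ is seen, the second term in (3.2) is a martingale. The third is of higher order in $e$. The main task is to bound the first.

### 3.1 Proof Strategy

Let $\mathcal F_0$ be generated by the fold assignment and the outcomes in $\mathcal I_0$. Let $\mathcal F_*$ be generated by the assignment and all outcomes outside $\mathcal I_*$.

#### 3.1.1 Step 1

We first need a bound for the pilot that has no logarithmic factor.

**Lemma 1.** Over $\mathcal P$, $\|\tilde\vartheta-\vartheta_0\|_\diamond\le C\sqrt n$ w.p.a.1.

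*Proof.* See Appendix A.1.

#### 3.1.2 Step 2

If $f_0\circ Z$ were equal to $A$, then $\Phi(b,L)$ would reduce to $-\langle A,L\rangle$, as in mean regression. Rule (2.2) makes $f_0\circ Z$ track $A$ on average. Because $\bar z$ times the density exceeds $|A^*_{it}|$, the sign of $Z_{it}$ determines the sign of the conditional mean of $D_{it}$, whatever the density is.

**Lemma 2.** Over $\mathcal P$, the following hold on an $\mathcal F_0$-measurable event that occurs w.p.a.1.

(i) For every $\mathcal F_*$-measurable $\vartheta$, $\ \mathbb E(|\Phi(\vartheta)|\mid\mathcal F_*)\le Cn\eta_n\|\vartheta\|_\diamond$.

(ii) $\mathbb E\big(\sup\{|\Phi(b,G)|:G\in\mathcal T,\ \|(b,G)\|_\diamond\le1\}\mid\mathcal F_*\big)\le Cn\eta_n$.

*Proof.* See Appendix A.2.

#### 3.1.3 Step 3

Lemmas 1 and 2 give the rate $\gamma_n$. To do better, the fitting error must behave like noise, so that it cannot align with $f_0\circ Z-A$. Stage 2 achieves this when the factors are detectable.

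**Lemma 3.** Let $s\ge1$ and consider $\mathcal P(\sigma_n)$. Fix $k\in\{1,2\}$ and write $\vartheta^{(k)}=(b,L)$ and $e=Q(\vartheta^{(k)})-Q_0$.

(i) W.p.a.1, $e=\omega+\nu$ with $\|\omega\|_\infty\le C\ell^3/\sqrt n$ and $\|\nu\|_F\le C\ell^7$.

(ii) There is a $d\in X\cdot(b-\beta_0)+\mathcal T$ with the following property. If the matrix $H$ depends only on the assignment and on outcomes outside $\bigcup_j\mathcal I_{k,j}$, then w.p.a.1
$$|\langle H,d\rangle|\le C\ell^7\|PH\|_F,\qquad|\langle H,e-d\rangle|\le C\ell^{-1}\|H\|_F .$$

*Proof.* See Appendix A.3.

#### 3.1.4 Step 4

For the lower bound we add one undetectable factor. Call a law *interior* if it satisfies Assumption 1 with $r-1$, $\alpha/2$ and $M/2$ in place of $r$, $\alpha$ and $M$, on the same interval $I$.

**Lemma 4.** Let $s\ge1/2$ and $\varepsilon>0$. There is a $c_\varepsilon>0$ such that every interior law is within total variation distance $\varepsilon$ of a mixture of laws in $\mathcal P$, all of which have first slope $\beta_{0,1}+c_\varepsilon\gamma_n$.

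*Proof.* See Appendix A.4.

## 4 Main Results and Their Consequences

**Theorem 1.** Let $s>0$.

(i) For every $x>0$,
$$\limsup_{n\to\infty}\ \sup_{\mathcal P}\ \mathbb P\big(|\hat\beta_1-\beta_{0,1}|>x\gamma_n\big)\le C/x .$$

(ii) There is a $c>0$ such that, with the infimum taken over all estimators,
$$\liminf_{n\to\infty}\ \inf_{\check\beta_1}\ \sup_{\mathcal P(c\sqrt n)}\mathbb P\big(|\check\beta_1-\beta_{0,1}|\ge c\gamma_n\big)\ge1/3 .$$

*Proof.* See Appendices A.5 and A.6.

The lower bound holds for every design that satisfies Assumption 2. The table shows some values of the rate.

| Smoothness | $s\downarrow0$ | $s=1/2$ | $s=1$ | $s=2$ | $s\uparrow\infty$ |
|---|---|---|---|---|---|
| Minimax rate | $(NT)^{-1/4}$ | $(NT)^{-3/8}$ | $(NT)^{-5/12}$ | $(NT)^{-9/20}$ | $(NT)^{-1/2}$ |

The two ends are limits of the exponent. They correspond to the known bound for the penalized estimator and to the rate for mean regression.

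### 4.1 On the Scope of the Lower Bound

The lower bound also affects inference at well-behaved distributions.

**Corollary 1.** Let $\delta\in(0,1/2)$. The interval $\hat\beta_1\pm C\gamma_n/\delta$ has asymptotic coverage at least $1-\delta$, uniformly over $\mathcal P$. Conversely, let $s\ge1/2$ and $\varepsilon>0$. Under any sequence of interior laws, every interval with this uniform coverage has length at least $c_\varepsilon\gamma_n$ with limiting probability at least $1-2\delta-\varepsilon$.

*Proof.* The first claim is Theorem 1(i). By Lemma 4, the interval contains both $\beta_{0,1}$ and $\beta_{0,1}+c_\varepsilon\gamma_n$ with the stated probability. ∎

For large $M$, interior laws include models with i.i.d. Gaussian errors and $r-1$ strong factors. Allowing for one additional factor of unknown strength therefore lengthens a valid interval by a power of $NT$, even if that factor is absent.

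Imposing the model at all quantile levels does not remove the difficulty.

**Proposition 1.** Let $s\ge1/2$ and let $X_1$ have entries in $\{0,1\}$. Then Theorem 1(ii) also holds with the supremum taken over the laws in $\mathcal P$ whose $v$-th quantile matrix has the form $X\cdot\beta(v)+L(v)$, with $\operatorname{rank}L(v)\le2$, for every $v\in(0,1)$.

*Proof.* See Appendix A.5.

### 4.2 On Factor Strength and Normal Inference

**Theorem 2.** The following hold uniformly over $\mathcal P(\sqrt n\log^{10}n)$.

(i) If $s\ge1$, then $\sqrt{NT}(\hat\beta_1-\beta_{0,1})=O_p(1)$.

(ii) If $s>1$, then $\sqrt{NT}(\hat\beta_1-\beta_{0,1})\to_d\mathcal N\big(0,\ \bar z^2u(1-u)/4\big)$.

*Proof.* See Appendix A.6.

By Theorem 1(ii), the factor $\log^{10}n$ cannot be replaced by a small constant. For $s\ge1$ and $a\in[0,1]$, the minimax rate over $\mathcal P(n^a)$ is therefore
$$n^{-1/2-s/(2s+1)}\ \text{ if }a<1/2,\qquad n^{-1}\ \text{ if }a>1/2 .$$
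The lower bound $n^{-1}$ is the usual parametric one (Appendix A.5). The exponent jumps at the detection threshold, and there is no intermediate regime on the polynomial scale.

Theorem 2 establishes the conclusion of Feng's conjecture under much less than strong factors, although for a different iteration from the one he proposes. Theorem 1 shows that no iteration can establish it without a strength condition.

## 5 Concluding Remarks

We have found the minimax rate for the slope in quantile regression with interactive fixed effects. We have also found, up to a power of $\log n$, the factor strength needed for $\sqrt{NT}$ inference. The gap between quantile and mean regression arises because an undetectable factor can move both the quantile and the density at that quantile.

The results concern one quantile level, fixed $p$ and $r$, independent cells and $N\asymp T$. The estimator takes the constants of the class as known. We have not optimized these constants or studied finite sample performance, and the variance in Theorem 2 is not efficient. The minimax rate when $N/T\to\infty$ remains open.

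## Appendix A Proofs

We use four standard facts.

**(T1)** An $N\times T$ matrix with independent, centered, uniformly bounded entries has expected spectral norm at most $C\sqrt n$ (Latała, 2005).

**(T2)** Let $\varphi_k$ be independent random functions, with $\varphi_k(a)$ confined to an interval of length $c_k(a)$. By the Efron–Stein inequality, $\operatorname{Var}\sup_a|\sum_k\varphi_k(a)|\le\sup_a\sum_kc_k(a)^2$ (Boucheron, Lugosi and Massart, 2013, Theorem 3.1).

**(T3)** Let $\varphi_k$ be independent random 1-Lipschitz functions that vanish at zero, and let $\varepsilon_k$ be independent random signs. Then $\mathbb E\sup_e|\sum_k\{\varphi_k(e_k)-\mathbb E\varphi_k(e_k)\}|\le4\,\mathbb E\sup_e|\sum_k\varepsilon_ke_k|$. This follows from symmetrization and Theorem 4.12 of Ledoux and Talagrand (1991).

**(T4)** Consider independent positive semidefinite $m\times m$ matrices of norm at most $\varrho$ whose sum has mean $I_m$. The sum has spectrum in $[0.9,1.1]$ except with probability $2me^{-c/\varrho}$ (Tropp, 2012, Theorem 1.1).

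Assumption 2 gives $n^2b_j=\langle A_j,Q(\vartheta)\rangle-\langle A_j,L\rangle$. Hence
$$n|b|+\|L\|_F\le C\|Q(\vartheta)\|_F+Cn^{-1/2}\|L\|_* .\tag{A.1}$$
It follows that
$$\|Q(\vartheta)\|_F\le C\|\vartheta\|_\diamond\ \text{ always},\qquad\|\vartheta\|_\diamond\le C\|Q(\vartheta)\|_F\ \text{ if }\operatorname{rank}L\le2r.\tag{A.2}$$

### A.1 Proof of Lemma 1

Let $\varphi_{it}(x)=\mathbb 1_{\mathcal I_0}(i,t)\{\rho_u(Y_{it}-q_{it}-x)-\rho_u(Y_{it}-q_{it})\}$. If $q_{it}+x\in I$, then
$$\mathbb E\varphi_{it}(x)=\frac14\int_0^xg_{it}\ge\frac{x^2}{8M}.$$
For a radius $R>0$, let $\mathcal Z$ be the supremum of $|\sum_{i,t}(\varphi_{it}-\mathbb E\varphi_{it})(Q(\vartheta)_{it})|$ over $\|\vartheta\|_\diamond\le R$. Facts (T3) and (T1) give $\mathbb E\mathcal Z\le C\sqrt nR$, and (T2) gives $\operatorname{Var}\mathcal Z\le CR^2$. We may thus fix $C_0$, independently of $R$, so that $\mathcal Z\le C_0\sqrt nR$ with probability at least $1-C/n$.

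Suppose that this event holds and that $\|\tilde\vartheta-\vartheta_0\|_\diamond\ge R$. By convexity there is a feasible point $\vartheta_0+(b,\Gamma)$, with $\|(b,\Gamma)\|_\diamond=R$, at which the objective is no larger than at $\vartheta_0$. Put $e=X\cdot b+\Gamma$.

Let $\Gamma^\perp=(I_N-UU')\Gamma(I_T-VV')$. Then $\|L_0+\Gamma^\perp\|_*=\|L_0\|_*+\|\Gamma^\perp\|_*$ and $\|\Gamma-\Gamma^\perp\|_*\le\sqrt{2r}\|\Gamma\|_F$. With (A.1), this gives
$$\|L_0+\Gamma\|_*-\|L_0\|_*\ge\|\Gamma\|_*-2\sqrt{2r}\|\Gamma\|_F\ge\tfrac23R-C\|e\|_F .$$
Comparing the two values of the objective,
$$0\ge\frac{\|e\|_F^2}{8M}-C\sqrt n\|e\|_F+C_0\sqrt nR\ge C_0\sqrt nR-Cn .$$
This is impossible when $R$ is a large multiple of $\sqrt n$. ∎

### A.2 Proof of Lemma 2

By (T1), (T2) and Chebyshev's inequality, w.p.a.1 we have $\|A^*\|\le C\sqrt n$ and $|\langle A^*-A,X_j\rangle|\le n^{3/2}$ for all $j$. We work on this event and that of Lemma 1, and condition on $\mathcal F_*$. Reveal the outcomes in $\mathcal I_*$ in the order of Stage 3. For a cell in $\mathcal I_*$, the mean $\bar f_{it}$ of $\hat f_{it}$ satisfies
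$$\bar f_{it}=f_{it}(Q(\tilde\vartheta)_{it})+O(h^s)\ge\frac1{2M},\qquad\mathbb E\hat f_{it}^2\le\frac Ch .$$
Outside $\mathcal I_*$, we have $Z_{it}=D_{it}=0$.

*One row.* The matrix $B_i$ is positive semidefinite and is determined by the earlier rows. By the Cauchy–Schwarz inequality, $\operatorname{tr}R_i\le(T\operatorname{tr}R_i^2)^{1/2}=h$. Hence $\operatorname{tr}B_i\le C$.

Let $y_{it}$ be the sum inside the sign in (2.2). Then
$$D_i'B_iD_i=\sum_t\{2y_{it}D_{it}+(B_i)_{tt}D_{it}^2\}.$$
On $\mathcal I_*$, the mean of $y_{it}D_{it}$ given the past is $-\bar z\bar f_{it}|y_{it}|-y_{it}A^*_{it}$. This is nonpositive, because $\bar z\bar f_{it}\ge4M\ge|A^*_{it}|$. Therefore
$$\mathbb E(D_i'B_iD_i\mid\text{earlier rows})\le C/h .\tag{A.3}$$
Each of the four terms of $B_i$ is positive semidefinite and so obeys the same bound. The last three terms give
$$\mathbb Em_i\le C,\qquad\mathbb E|\langle D,X_j\rangle|\le Cn\sqrt{n/h},\qquad\mathbb E\|D\hat V\|_F\le C\sqrt{n/h}.\tag{A.4}$$

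*All rows.* For positive semidefinite $S$, define
$$\Psi(S)=\min_{v>\|S\|}\Big\{v+\frac T{h^2}\operatorname{tr}(vI_T-S)^{-1}\Big\}.$$
Then $\Psi(S)\ge\|S\|$ and $\Psi(0)=2T/h$. The minimizer for $S_{i-1}$ is $v_i$. Since $D_i'R_iD_i/m_i<1$, the matrix $v_iI_T-S_i$ is positive definite. By the Sherman–Morrison formula and the choice of $m_i$, its inverse is $R_i+R_iD_iD_i'R_i$. Consequently,
$$\Psi(S_i)\le\Psi(S_{i-1})+\frac T{h^2}D_i'R_i^2D_i ,$$
and (A.3) yields $\mathbb E\|S_N\|\le Cn/h$.

For a fixed unit vector $a\in\mathbb R^N$, the Cauchy–Schwarz inequality gives $|D'a|^2\le\|S_N\|\sum_ia_i^2m_i$. A second application gives $\mathbb E|D'a|\le C\sqrt{n/h}$. Applying this to the left singular vectors of a fixed $L$ and to the columns of $\hat U$, we obtain
$$\mathbb E|\langle D,L\rangle|\le C\sqrt{n/h}\,\|L\|_*,\qquad\mathbb E\|\hat U'D\|_F\le C\sqrt{n/h}.\tag{A.5}$$

*Conclusion.* Note that $\sqrt n\le\sqrt{n/h}=nh^s\le n\eta_n$. Decompose
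$$f_0\circ Z=A^*+D-E_1-E_2,\qquad E_1=(\hat f-\bar f)\circ Z,\quad E_2=(\bar f-f_0)\circ Z .$$
We bound the four contributions to $\Phi$.

* On our event, $|n^2b_1-\langle A^*,Q(\vartheta)\rangle|\le C\sqrt n\|\vartheta\|_\diamond$ for all $\vartheta$.
* The contribution of $D$ is bounded by (A.4) and (A.5). For part (ii), use $|\langle D,G\rangle|\le(\|\hat U'D\|_F+\|D\hat V\|_F)\|G\|_F$ for $G\in\mathcal T$.
* The entries of $E_1$ are martingale differences with variance at most $C/h$. Thus $\mathbb E\langle E_1,H\rangle^2\le C\|H\|_F^2/h$ for fixed $H$. As $\dim\mathcal S\le Cn$, also $\mathbb E\|PE_1\|_F^2\le Cn/h$.
* We have $|E_{2,it}|\le C(h^s+|Q(\tilde\vartheta)_{it}-q_{it}|^{s'})$. Lemma 1 and Jensen's inequality give $\|E_2\|_F\le Cn(h^s+n^{-s'/2})\le Cn\eta_n$.

Both parts follow from these bounds and (A.2). ∎

### A.3 Proof of Lemma 3

We work on the event of Lemma 1. By Weyl's inequality, $\hat U$ and $\hat V$ have exactly $\operatorname{rank}L_0$ columns. If this rank is zero, the maps $\mathcal E$ and $\mathcal B_j$ below vanish.

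*(a) An expansion of the error.* Since $\|(I_N-\hat U\hat U')L_0\|\le C\sqrt n$, we have $\|(I_N-\hat U\hat U')U\|\le C\ell^{-10}$, and likewise for $V$. Define
$$O_U=I_N-U(\hat U'U)^{-1}\hat U',\qquad O_V=I_T-V(\hat V'V)^{-1}\hat V'.$$
Then $\|O_U\|\le C$, $O_UU=0$ and $\|O_U\hat U\|\le C\ell^{-10}$, and likewise for $O_V$.

For $x\in\mathcal S$, let $x^L\in\mathcal T$ be the second term of its decomposition $X\cdot b+G$. By (A.2), $\|x^L\|_F\le C\|x\|_F$. For $x,y\in\mathcal S$, set
$$\mathcal Ex=-O_Ux^LO_V',\qquad\mathcal B_j(x,y)=(O_Ux^L\hat V)(\hat U'G_j\hat V)^{+}(\hat U'y^LO_V').$$
Then $\|\mathcal Ex\|_F\le C\ell^{-10}\|x\|_F$. Let
$$d_j=X\cdot(b_j-\beta_0)+G_j-P_{\mathcal T}L_0,\qquad e_j=X\cdot b_j+\Pi(G_j)-Q_0 .$$

Suppose that $\|d_j\|_F\le\sqrt n\ell^2$. Then $\hat U'G_j\hat V=\hat U'L_0\hat V+\hat U'd_j^L\hat V$ is invertible, and its inverse has norm at most $C/\sigma_n$. Hence $\|\mathcal B_j(x,y)\|_F\le C\|x\|_F\|y\|_F/\sigma_n$. We claim that
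$$e_j=d_j+\mathcal Ed_j+\mathcal B_j(d_j,d_j).\tag{A.6}$$
Indeed, $\Pi(G_j)-G_j$ is orthogonal to $\mathcal T$, and hence so is $e_j-d_j=\Pi(G_j)-L_0-d_j^L$. Matrices orthogonal to $\mathcal T$ are fixed by $H\mapsto O_UHO_V'$. Since $O_UL_0=0$, we get $e_j-d_j=O_U\Pi(G_j)O_V'+\mathcal Ed_j$. Finally, $O_UG_j\hat V=O_Ud_j^L\hat V$ and $\hat U'G_jO_V'=\hat U'd_j^LO_V'$, which proves (A.6).

*(b) Contraction.* For $x\in\mathcal S$, the matrix $x+\mathcal Ex$ lies in the nonrandom space
$$\mathcal S_0=\{X\cdot b+U\Gamma_1+\Gamma_2V'\}.$$
By (A.2) and the bound on the rows of $U$ and $V$,
$$\|y\|_\infty\le Cn^{-1/2}\|y\|_F\quad\text{for }y\in\mathcal S_0.\tag{A.7}$$
Also $\|W_j\|_\infty\le C\ell^2$. Apply (T4) on $\mathcal S_0$ with $\varrho=C\ell^2/n$. W.p.a.1, $\langle y,W_j\circ y\rangle/\|y\|_F^2\in[0.9,1.1]$ for all $j$ and all nonzero $y\in\mathcal S_0$. The bound on $\mathcal E$ then gives
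$$\tfrac12\|x\|_F^2\le\langle x,W_j\circ x\rangle\le2\|x\|_F^2\quad\text{for }x\in\mathcal S .$$
We condition on $\mathcal F_0$ from now on and assume this event. It implies that the maps $x\mapsto W_j\circ x$ on $\mathcal S$ and $H\mapsto P(W_j\circ H)$ have norm at most $\sqrt{2/\pi_j}\le C\ell$.

Let $c_*=1/(8M^2)$, and let $\bar g$ be any matrix with entries in $[1/M,M]$. On $\mathcal S$, the self-adjoint map $x\mapsto x-\kappa P(W_j\circ\bar g\circ x)$ has norm at most $1-2c_*$. Therefore, if $x\in\mathcal S$ and $\|y-x\|_F\le C\ell^{-8}\|x\|_F$, then
$$\|x-\kappa P(W_j\circ\bar g\circ y)\|_F\le(1-c_*)\|x\|_F .\tag{A.8}$$

*(c) Frobenius bounds.* Put $\xi_j=\xi(e_{j-1})$. Given the earlier steps, its entries on $\mathcal I_{k,j}$ are independent and centered, and each lies in an interval of length one. Iteration (2.1) reads
$$d_j=d_{j-1}-\kappa P\{W_j\circ g(e_{j-1})\}+\kappa P(W_j\circ\xi_j).$$
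Define a second sequence in $\mathcal S$ by $\zeta_0=0$ and
$$\omega_j=\zeta_j+\mathcal E\zeta_j+\mathcal B_j(\zeta_j,\zeta_j),\qquad\zeta_j=\zeta_{j-1}-\kappa P(W_j\circ f_0\circ\omega_{j-1})+\kappa P(W_j\circ\xi_j).$$

The norm $\|P(W_j\circ\xi_j)\|_F$ has second moment at most $Cn/\pi_j$. By (T2), its variance given the earlier steps is at most $2/\pi_j$. Thus the event
$$\Omega=\{\|P(W_j\circ\xi_j)\|_F\le C\sqrt n(J-j+1)\text{ for all }j\}$$
has probability at least $1-CJ/n$.

We have $\|d_0\|_F\le C\sqrt n$. On $\Omega$, suppose that $d_{j-1}$ and $\zeta_{j-1}$ have Frobenius norm at most $\sqrt n\ell^2$. By (3.1), (A.6) and (A.8), the next step multiplies each norm by at most $1-c_*$ and adds at most $C\sqrt n(J-j+1)$. By induction,
$$\|d_j\|_F+\|\zeta_j\|_F\le C\sqrt n(J-j+1)\le\sqrt n\ell^2\quad\text{for all }j.$$
In particular, $\|e_J\|_F\le C\sqrt n$. By (A.2), the safeguard is not triggered once $C_1$ is large enough.

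*(d) Linear functionals of $\zeta_j$.* Let $\varrho_j$ be the supremum of $\mathbb P(\Omega\cap\{|\langle H,\zeta_j\rangle|>\ell^3\})$ over fixed $H$ with $\|H\|_F\le1$. Then $\varrho_0=0$.

Expand a fixed $H$ in its singular value decomposition. For each pair $(a,a_*)$ of singular vectors, the coordinates of $a'O_U\zeta_j^L\hat V$ and $\hat U'\zeta_j^LO_V'a_*$ are fixed linear functionals of $\zeta_j$ with norm at most $C$. There are at most $Cn$ of them in all. Hence, on $\Omega$ and outside an event of probability $Cn\varrho_j$,
$$|\langle H,\mathcal B_j(\zeta_j,\zeta_j)\rangle|\le C\ell^6\|H\|_*/\sigma_n\le C\ell^{-4}\|H\|_F .\tag{A.9}$$

Now let $\|H\|_F\le1$. The recursion splits $\langle H,\zeta_j\rangle$ into three terms.

* The first is $\langle H,\zeta_{j-1}-\kappa P\{W_j\circ f_0\circ(\zeta_{j-1}+\mathcal E\zeta_{j-1})\}\rangle$. By (A.8), it is a fixed functional of $\zeta_{j-1}$ with norm at most $1-c_*$. On $\Omega$ it is at most $(1-c_*)\ell^3$ in absolute value, outside probability $\varrho_{j-1}$.
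* The second is $-\kappa\langle W_j\circ f_0\circ PH,\mathcal B_{j-1}(\zeta_{j-1},\zeta_{j-1})\rangle$. By (A.9), on $\Omega$ it is $O(\ell^{-3})$ outside probability $Cn\varrho_{j-1}$.
* The third is $\kappa\langle W_j\circ PH,\xi_j\rangle$. By Hoeffding's inequality, it is at most $c_*\ell^3/2$ in absolute value, outside probability $2e^{-c\ell^4}$.

Thus $\varrho_j\le Cn\varrho_{j-1}+2e^{-c\ell^4}$. Since $(Cn)^J\le e^{C\ell^2}$, we conclude that $\varrho_j\le e^{-\ell^3}$ for all $j\le J$.

Apply this to the entries of $\zeta_j+\mathcal E\zeta_j$, using (A.7). Apply the first inequality in (A.9) to the matrices with a single unit entry. A union bound shows that w.p.a.1
$$\max_j\|\omega_j\|_\infty\le C\ell^3/\sqrt n .\tag{A.10}$$

*(e) The remainder.* Put $\Delta_j=d_j-\zeta_j$ and $\nu_j=e_j-\omega_j$. By (A.6) and bilinearity,
$$\|\nu_j-\Delta_j\|_F\le C\ell^{-8}\|\Delta_j\|_F .$$
By (3.1) with $s'=1$, we can write $g(e_j)-f_0\circ\omega_j=\bar g_j\circ\nu_j+\Xi_j$, where $\bar g_j$ has entries in $[1/M,M]$ and $|\Xi_{j,it}|\le C\omega_{j,it}^2$. By (A.10), $\|\Xi_j\|_F\le C\ell^6$. Subtracting the two recursions and using (A.8),
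$$\|\Delta_j\|_F\le(1-c_*)\|\Delta_{j-1}\|_F+C\ell^7 .$$
As $(1-c_*)^J\le1/n$, we obtain $\|\Delta_J\|_F\le C\ell^7$ and $\|\nu_J-\Delta_J\|_F\le C/\ell$. With (A.10), this proves (i).

For (ii), take $d=d_J=\zeta_J+\Delta_J$, so that
$$e-d=\mathcal E\zeta_J+\mathcal B_J(\zeta_J,\zeta_J)+(\nu_J-\Delta_J).$$
Given $\mathcal F_0$, the matrix $H$ is independent of the run and may be treated as fixed. The two inequalities follow from part (d), the bound on $\mathcal E$, and the bounds just obtained. ∎

### A.4 Proof of Lemma 4

We begin with a general bound. For each cell, let $P_{it}^+$ and $P_{it}^-$ be laws with average $P_{it}$, and suppose that $w_{it}=\chi^2(P_{it}^+,P_{it})\le w<1/n$. Let $\lambda_i$ and $\phi_t$ be independent random signs, and let $\bar P$ be the mixture of $\bigotimes_{i,t}P_{it}^{\lambda_i\phi_t}$ over these signs. The product of two independent copies of the signs has the same law as one copy. Hence
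$$1+\chi^2\Big(\bar P,\bigotimes P_{it}\Big)=\mathbb E\prod_{i,t}(1+w_{it}\lambda_i\phi_t).$$
The right side is a polynomial in the $w_{it}$ with nonnegative coefficients. It is therefore at most
$$\mathbb E\exp\Big(w\sum_i\lambda_i\sum_t\phi_t\Big)\le\mathbb E\exp\Big\{\frac{w^2T}2\Big(\sum_i\lambda_i\Big)^2\Big\}\le(1-w^2n^2)^{-1/2}.\tag{A.11}$$
The total variation distance is thus small whenever $wn$ is small.

Fix a smooth bump function $\chi$ that equals one on $[-1/2,1/2]$ and vanishes outside $(-1,1)$. For a small constant $\varepsilon_0>0$, put $\epsilon=\varepsilon_0n^{-1/2}$ and $b=\varepsilon_0^2\gamma_n$. Since $s\ge1/2$, we have $\gamma_n=n^{-1/2}h^s$, $\epsilon\le h/2$ and $n^{-s'/2}\le h^s$.

Consider one cell, with distribution function $F$ under the interior law. Let $y_0=q_{it}+bX_{1,it}$, and define
$$a_0=\frac{F(y_0-\epsilon)-F(y_0+\epsilon)}2,\qquad a_1=\frac{2u-F(y_0+\epsilon)-F(y_0-\epsilon)}{2\epsilon},$$
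$$\Upsilon(y)=a_0\,\chi(y-y_0)+a_1(y-y_0)\,\chi\Big(\frac{y-y_0}h\Big),\qquad F^\pm=F\pm\Upsilon .$$
By construction, $F^\pm(y_0\pm\epsilon)=u$. Moreover, $|a_0|\le C\epsilon$ and
$$|a_1|\le C(b/\epsilon+\epsilon^{s'})\le C\varepsilon_0^{1/2}h^s .$$
Since $h^{2s+1}=1/n$, it follows that $\|\Upsilon'\|_{C^s}\le C\varepsilon_0^{1/2}$ and $\int(\Upsilon')^2\le C\varepsilon_0/n$.

For small $\varepsilon_0$, the $F^\pm$ are therefore distribution functions that satisfy Assumption 1(ii). Given the signs, the matrix of $u$-th quantiles is
$$X\cdot\beta_0+bX_1+L_0+\epsilon\lambda\phi'.$$
The last two terms together have rank at most $r$, so the law belongs to $\mathcal P$. Bound (A.11) applies with $w=C\varepsilon_0/n$. ∎

### A.5 Proofs of Theorem 1(ii) and Proposition 1

Suppose a law and a mixture are within total variation distance $1/3$ and their slopes differ by $b$. Then every estimator errs by at least $b/2$, with probability at least $1/3$, under that law or under some component of the mixture.

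Let $F_*$ have constant density $f_*=2/M$ on $I$, with $F_*(0)=u$. Such a distribution exists by the lower bound on $M$.

*Theorem 1(ii) for $s\ge1/2$.* Apply Lemma 4 to the interior law under which every $Y_{it}$ has distribution $F_*$. The components of the mixture have fixed effect matrix $\epsilon\lambda\phi'$. Its singular value is $\varepsilon_0\sqrt n$ and its singular vectors have entries of equal size. All these laws lie in $\mathcal P(\varepsilon_0\sqrt n)$.

*Theorem 1(ii) for $s<1/2$.* Keep $\epsilon=\varepsilon_0n^{-1/2}$ and put $b=\varepsilon_0\epsilon^{1+s}$, which is a constant multiple of $\gamma_n$. Define
$$F_{it}(y)=F_*(y)-f_*bX_{1,it}\,\chi(y/\epsilon),\qquad F_{it}^\pm(y)=F_{it}(y)\mp f_*\epsilon\,\chi(y).$$
Their densities are within $C\varepsilon_0$ of $f_*$ in $C^s(I)$. We have $F_{it}(bX_{1,it})=u$ and $F_{it}^\pm(\pm\epsilon)=u$. Thus $\bigotimes F_{it}$ has first slope $b$ and no factor. Each component of the mixture has slope zero and fixed effect matrix $\epsilon\lambda\phi'$. Bound (A.11) applies with $w=C\epsilon^2$. ∎

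*The parametric bound used in Section 4.2.* Compare $F_*$ with $F_*(y)-f_*bX_{1,it}\chi(y)$. Both laws have $L_0=0$, and their slopes differ by $b$. The $\chi^2$ divergence per cell is at most $Cb^2$, so we may take $b=c/n$.

*Proposition 1.* Use model (1.1), with regressor $X_1$, $c_0=M/4$, $c_1=M/2$, $\epsilon=\varepsilon_0n^{-1/2}$, $\tau=\varepsilon_0h^s$ and
$$a(v)=\epsilon\,\chi\Big(\frac{v-u}{u\wedge(1-u)}\Big)+\tau(v-u)\,\chi\Big(\frac{v-u}h\Big).$$
Then $\|a\|_{C^{s+1}}\le C\varepsilon_0$ and $\int(a')^2\le C\varepsilon_0^2/n$.

For $x\in\{0,1\}$, the two functions $c_x(v-u)\pm a(v)$ are increasing and have a common range that contains $I$. Their inverses are distribution functions $F_x^\pm$. The densities differ from $1/c_x$ by at most $C\varepsilon_0$ in $C^s$ and by at most $C\varepsilon_0n^{-1/2}$ in $L^2$. Given the signs, the model holds at every quantile with rank at most two. At $u$, the rank is one and the slope is zero.

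Now let $Y_{it}$ have distribution $(F_x^++F_x^-)/2$, where $x=X_{1,it}$. Since $X_1$ is binary, this law satisfies the model at every quantile with rank at most one. For $|y|\le C\epsilon$,
$$F_x^\pm(y)=u+\frac{y\mp\epsilon}{c_x\pm\tau},$$
so the $u$-th quantile of the average is $-\epsilon\tau/c_x$. The slope of this law at $u$ is $\epsilon\tau(1/c_0-1/c_1)=2\varepsilon_0^2\gamma_n/M$. Bound (A.11) applies with $w=C\varepsilon_0^2/n$. ∎

### A.6 Proofs of Theorems 1(i) and 2

Let $\vartheta$ be $\vartheta^{(1)}$, $\vartheta^{(2)}$ or their average, and let $e=Q(\vartheta)-Q_0$. Each is $\mathcal F_*$-measurable. By Lemma 1 and the safeguard, w.p.a.1
$$\|\vartheta-\vartheta_0\|_\diamond+\|e\|_F\le C\sqrt n .$$

*Theorem 1(i).* We bound the three terms of (3.2), conditionally on $\mathcal F_*$. By Lemma 2(i), the first has mean absolute value at most $Cn^{3/2}\eta_n$. The second is a martingale with variance at most $Cn^2$. By (3.1) and Jensen's inequality, the third is at most
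$$C\sum_{i,t}|e_{it}|^{1+s'}\le Cn^{3/2-s'/2}\le Cn^{3/2}\eta_n .$$
Since $n\le n^{3/2}\eta_n=n^2\gamma_n$, Markov's inequality completes the proof. ∎

*Theorem 2.* It suffices to argue along an arbitrary sequence of laws in $\mathcal P(\sigma_n)$.

On $\mathcal S$, the functional $X\cdot b+G\mapsto\Phi(b,G)$ has the form $\langle H,\cdot\rangle$ with $H\in\mathcal S$. By Lemma 2(ii) and (A.2), $\|H\|_F=O_p(n\eta_n)$. Both $H$ and $Z$ depend only on $\mathcal F_0$ and the outcomes in $\mathcal I_*$. With $e$ and $d$ as in Lemma 3(ii),
$$\Phi(\vartheta^{(k)}-\vartheta_0)=\langle H,d\rangle-\langle f_0\circ Z,e-d\rangle=O_p(n\eta_n\ell^7+n/\ell)=o_p(n).$$
By linearity, the same holds at the average.

The martingale $\langle Z,\xi(e)-\xi(0)\rangle$ has conditional variance at most $C\sum_{i,t}|e_{it}|\le Cn^{3/2}$, and so it is $o_p(n)$. Write $e^{(1)},e^{(2)}$ for the errors of the two runs, $\bar e$ for their average, and $\mathcal R(e)=\langle Z,g(e)-f_0\circ e\rangle$. Then (2.3) and (3.2) give
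$$n^2(\hat\beta_1-\beta_{0,1})=\langle Z,\xi(0)\rangle-\Big\{2\mathcal R(\bar e)-\tfrac12\mathcal R(e^{(1)})-\tfrac12\mathcal R(e^{(2)})\Big\}+o_p(n).\tag{A.12}$$
For $s\ge1$, we have $|\mathcal R(e)|\le C\|e\|_F^2\le Cn$. As $\langle Z,\xi(0)\rangle=O_p(n)$, this proves (i).

Let $s>1$, put $s''=(s-1)\wedge1$, and let $\dot f$ have entries $f_{it}'(q_{it})$. For all $x$,
$$|g_{it}(x)-f_{0,it}x-\tfrac12\dot f_{it}x^2|\le C\big(x^2\wedge|x|^{2+s''}\big).$$
At $x=\omega_{it}+\nu_{it}$, the right side is at most $C(|\omega_{it}|^{2+s''}+\nu_{it}^2)$. By Lemma 3(i), its sum over the cells is $o_p(n)$ for each of $e^{(1)}$, $e^{(2)}$ and $\bar e$. The squared terms cancel, and the expression in braces in (A.12) equals
$$\tfrac12\langle Z\circ\dot f\circ e^{(2)},e^{(1)}\rangle+o_p(n).$$
The matrix $Z\circ\dot f\circ e^{(2)}$ uses no outcome from the first run and has Frobenius norm $O_p(\sqrt n)$. By Lemma 3(ii), the inner product is $O_p(\sqrt n\,\ell^7)=o_p(n)$.

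Finally,
$$\langle Z,\xi(0)\rangle=\sum_{i,t}Z_{it}\{u-\mathbb 1(Y_{it}\le q_{it})\}$$
is a martingale with bounded increments. Its conditional variances sum to exactly $\bar z^2u(1-u)|\mathcal I_*|$, and $|\mathcal I_*|/n^2\to_p1/4$. The martingale central limit theorem gives (ii). ∎
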